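\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Nt}{\widetilde N}
\newcommand{\e}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} #2\par\smallskip}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\BMO}{BMO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[A characterisation of the parabolic Regularity problem]{A characterisation of the parabolic Regularity problem on time-varying domains}
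\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=\di(A\nabla\cdot)-\partial_t$ have bounded, measurable, uniformly elliptic coefficients on a $\Lip(1,1/2)$ cylinder or graph domain. Dindo\v{s} and Dyer proved that solvability of the Regularity problem $(R)_p$ implies solvability of the adjoint Dirichlet problem $(D^*)_{p'}$.

We prove that $(R)_p$ holds if and only if $(D^*)_{p'}$ holds, the boundary has half a time derivative in $\BMO$, and the solutions with linear boundary data satisfy a local $L^1$ bound. Explicit examples show that neither extra condition can be omitted, so the converse of the Dindo\v{s}--Dyer theorem is false. As an application we solve the Regularity problem for coefficients satisfying a Carleson condition on Lewis--Murray graph domains, with no smallness assumptions.
\end{abstract}
\maketitle

\section{Introduction}

This paper determines the exact relation between the Regularity problem for
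\[
L=\di(A\nabla\cdot)-\partial_t
\]
and the Dirichlet problem for $L^*=\di(A^*\nabla\cdot)+\partial_t$ on a $\Lip(1,1/2)$ domain $\Omega\subset\R^{n+1}$. The real matrix $A(X,t)$ is measurable, need not be symmetric, and satisfies
\begin{equation}\label{E:ell}
\lambda_0|\xi|^2\le A\xi\cdot\xi\quad(\xi\in\R^n),\qquad |A|\le\lambda_0^{-1}.
\end{equation}

For elliptic operators on Lipschitz domains, Kenig and Pipher \cite{KP93} showed that $(R)_p$ implies $(D^*)_{p'}$, where $p'=p/(p-1)$. Shen \cite{She07} found a partial converse: under $(D^*)_{p'}$, either $(R)_p$ holds or $(R)_q$ fails for every $q$. The parabolic implication $(R)_p\Rightarrow(D^*)_{p'}$ is due to Dindo\v{s} and Dyer \cite{DD17}, who work on $\Lip(1,1/2)$ cylinders. Shen's dichotomy was carried over to Lipschitz cylinders by Dindo\v{s} and E.~Nystr\"om \cite{DN24}, and recently by Dindo\v{s} \cite{Din26} to graph domains satisfying the Lewis--Murray condition $D_t^{1/2}\phi\in\BMO$. These results do not decide whether the second alternative ever occurs; the elliptic form of this question is recorded as open in \cite{DLP24}.

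The parabolic Regularity problem has so far been solved one class of operators at a time. Hofmann and Lewis \cite{HL96,HL99} treated the heat equation when $\|D_t^{1/2}\phi\|_{\BMO}$ is small. On domains that do not vary in time, Dindo\v{s}, Li and Pipher \cite{DLP24} treated coefficients satisfying a Carleson condition, and Dindo\v{s}, Pipher and Ulmer \cite{DPU25} transversally independent coefficients. The extension of \cite{DLP24} to time-varying domains is described in \cite{Din26} as work in progress.

Our main result strengthens the conclusion of \cite{DD17} until it becomes equivalent to the hypothesis. The precise definitions are in Section \ref{S:bvp}.

\begin{theorem}\label{T:main}
Let $\Omega$ be a $\Lip(1,1/2)$ cylinder or graph domain, let $A$ satisfy \eqref{E:ell}, and let $1<p<\infty$. Then $(R)_p$ is solvable if and only if $(D^*)_{p'}$ is solvable and the following two conditions hold.
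\begin{itemize}
\item[(LM)] The functions $\phi$ whose graphs form $\partial\Omega$ satisfy $D_t^{1/2}\phi\in\BMO$.
\item[(T)] For each boundary cube $Q$ and $1\le i\le n-1$, the solution $U_i^Q$ whose datum is the linear function $x_i-x_i(Q)$, cut off near $Q$, satisfies $\fint_Q\Nt(\nabla U_i^Q)\le C$.
\end{itemize}
\end{theorem}

Neither (LM) nor (T) involves $p$. Hence Theorem \ref{T:main} contains the dichotomies of \cite{DN24,Din26} stated above, extends them to bounded time-varying cylinders, and says which alternative occurs. It also shows that $(R)_p$ for a single operator, however rough, forces the Lewis--Murray condition. The corresponding statement for the Dirichlet problem is known for the heat equation \cite{BHMN25} and under an $L^1$ Carleson condition on the coefficients \cite{BFHH25}. Part (b) of the next theorem shows that it fails in general.

\begin{theorem}\label{T:ex}
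Neither {\rm(T)} nor {\rm(LM)} can be removed from Theorem \ref{T:main}.
\begin{itemize}
\item[(a)] Let $n\ge2$, $\epsilon>0$ and $\Omega=\mathcal O\times\R$, where $\mathcal O$ is the half-space $\{x_0>0\}$ or a smooth bounded domain that agrees with it near the origin. There is a diagonal, time-independent $A\in C^\infty(\mathcal O)\cap C(\overline{\mathcal O})$ with $|A-I|\le\epsilon$ such that $(D)_q$ and $(D^*)_q$ are solvable for all $1<q<\infty$, but some solution with datum in $C_c^\infty$ has $\Nt(\nabla u)=\infty$ on a set of positive measure.
\item[(b)] On every $\Lip(1,1/2)$ graph domain there is an operator satisfying {\rm(T)} and $(D^*)_q$ for all $1<q<\infty$. If the graph violates {\rm(LM)}, then $(R)_p$ fails for this operator for every $p$.
\end{itemize}
\end{theorem}

Graphs violating (LM) exist by \cite{KW88,LM95}. The construction in (a) is stationary, so it applies to the elliptic operator $\di(A\nabla\cdot)$ as well. The elliptic Regularity problem is also studied in the recent preprint \cite{MPU26}, which we have not been able to consult in full, and we claim no priority for the elliptic case of (a).

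For coefficients with small mean oscillation at most scales, the testing condition is not needed. With $T_r(z)$ the Carleson box defined in Section \ref{S:dom}, put $\alpha_A(z,r)^2=\inf_{A_0}\fint_{T_r(z)}|A-A_0|^2$, the infimum being over constant matrices. The parabolic form of the weak Dahlberg--Kenig--Pipher condition of \cite{DLM22} asks that, for all admissible cubes,
\begin{equation}\label{E:wDKP}
\int_{Q_r(z_0)}\int_0^r\alpha_A(z,s)^2\,\frac{ds}{s}\,dz\le C|Q_r|.
\end{equation}

\begin{theorem}\label{T:DKP}
Let $\Omega$, $A$ and $p$ be as in Theorem \ref{T:main}.
\begin{itemize}
\item[(a)] If \eqref{E:wDKP} holds, then $(R)_p$ is equivalent to $(D^*)_{p'}$ together with {\rm(LM)}.
\item[(b)] Let $\Omega$ be a graph domain and suppose that
\[
\sup_{B_{\delta(P)/2}(P)}\big(\delta|\nabla A|^2+\delta^3|\partial_tA|^2\big)\,dP
\]
is a Carleson measure, where $\delta$ is the distance to $\partial\Omega$. Then the Regularity problem is solvable for some exponent if and only if $D_t^{1/2}\phi\in\BMO$.
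\item[(c)] For the heat equation on any $\Lip(1,1/2)$ graph domain with $n\ge2$, $(R)_p$ and $(D^*)_{p'}$ are equivalent.
\end{itemize}
\end{theorem}

Theorem \ref{T:main} is modelled on the $T(1)$ theorem \cite{DJ84} and its use in the square root problem \cite{AT98}. For the Dirichlet-to-Neumann map, $(D^*)_{p'}$ replaces the kernel bounds, (T) is the condition on $T1$, and (LM) turns out to be the condition on $T^*1$. In the proof we expand a solution at a boundary point in terms of the $U_i^Q$ and the Green function, much as correctors are used in \cite{AL87}. The coefficient of the Green function has square summable increments. Conservation of flux makes it close to a martingale, and so it is bounded at most points. A good-$\lambda$ inequality, used as in \cite{She07}, then gives the $L^p$ bound.

Section 2 contains the definitions and Section 3 the estimates for solutions. Theorems \ref{T:main}, \ref{T:ex} and \ref{T:DKP} are proved in Sections 4, 5 and 6.

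\section{Preliminaries}

Points are written $P=(X,t)=(x_0,z)$ with $z=(x,t)\in\R^{n-1}\times\R=\R^n$, and $\nabla$ acts in the spatial variables. Distances, balls, $\BMO$ and the Hardy--Littlewood operator $M$ are parabolic. Put $\|z\|=\max(|x|_\infty,|t|^{1/2})$, $Q_r(z)=\{y:\|y-z\|<r\}$, $Q_r=Q_r(0)$ and $\lambda Q_r(z)=Q_{\lambda r}(z)$. Then $|Q_r|\sim r^d$ with $d=n+1$. Fix $\eta\in C_c^\infty(Q_3)$ with $0\le\eta\le1$ and $\eta=1$ on $Q_2$. Its translate and dilate $\eta_Q$ equals $1$ on $2Q$ and is supported in $3Q$.

\subsection{Lip(1,1/2) domains}\label{S:dom}
A \emph{graph domain} is a set $\{x_0>\phi(z)\}$ with $|\phi(z)-\phi(y)|\le\ell\|z-y\|$. A \emph{$\Lip(1,1/2)$ cylinder} is as in \cite[Definition 2.2]{DD17}. Its time slices are Lipschitz domains of diameter $\sim r_0$. Its boundary is covered by boxes $\mathbb Z_j$ of size $\sim r_0$, boundedly many for each time interval of length $r_0^2$. After a translation and a spatial rotation, it coincides in $8\mathbb Z_j$ with a graph domain. We call these coordinates a \emph{chart}. A graph domain has one chart and $r_0=\infty$.

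In a chart we identify $z$ with the boundary point $(\phi(z),z)$. The boundary measure $d\sigma=d\mathcal H^{n-1}dt$ is then comparable to $dz$, and $h=x_0-\phi(z)$ is comparable to $\delta=\dist(\cdot,\partial\Omega)$. Functions of $z$ are extended to be independent of $x_0$. Set
\begin{gather*}
T_r(z)=\{(x_0,y):y\in Q_r(z),\ 0<h<r\},\\
V_r(z)=(\phi(z)+r,z),\qquad V_r^\pm(x,t)=V_r(x,t\pm2r^2).
\end{gather*}
On a graph domain every cube is \emph{admissible}. On a cylinder, a cube $Q$ in the $j$th chart is admissible if $\kappa Q$ lies in the base of $4\mathbb Z_j$, where $\kappa$ is a large constant. Implicit constants may depend on $n$, $\lambda_0$, the character of $\Omega$, the exponents, and the constants in the hypotheses in force.

\subsection{Maximal functions}
Let $\Gamma(z)=\{P\in\Omega:\dist(P,z)<a\delta(P)\}$, with $a$ so large that the cones contain the vertical segments of each chart. Define
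\[
\Nt(\nabla u)(z)=\sup_{P\in\Gamma(z)}\Big(\fint_{B_{\delta(P)/2}(P)}|\nabla u|^2\Big)^{1/2},
\]
and let $\Nt^r$ be the same supremum restricted to $\delta(P)<r$. We also use
\[
\CC^ru(z)=\sup_{0<s\le r}\fint_{T_s(z)}|\nabla u|,\qquad [u]_{z,r}=\fint_{T_r(z)}\Big(|\nabla u|+\frac{|u|}r\Big).
\]

\subsection{The parabolic Sobolev space}\label{S:sob}
Let $\D$ be the multiplier on $\R^n$ whose symbol is the positive root $\varrho$ of $|\xi|^2\varrho^{-2}+\tau^2\varrho^{-4}=1$, and let $\D_n=\partial_t\D^{-1}$. The kernel of $\D^{-1}$ is smooth away from $0$ and homogeneous of degree $1-d$. For $1<q<\infty$ one has $\|\D f\|_q\sim\|\nabla f\|_q+\|D_t^{1/2}f\|_q$ (see \cite{DD17}), and multiplication by a test function is bounded for the norm $\|f\|_q+\|\D f\|_q$. By \cite{HL96},
\begin{equation}\label{E:HL}
\|\nabla\phi\|_\infty+\|D_t^{1/2}\phi\|_{\BMO}\sim\|\nabla\phi\|_\infty+\|\D_n\phi\|_{\BMO}.
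\end{equation}

\begin{lemma}\label{L:loc}
Let $1<q<\infty$, $f\in C_c^\infty(\R^n)$, and let $f_Q$ be the mean of $f$ on a cube $Q$ of radius $r$. Then
\[
\|\D(\eta_Q(f-f_Q))\|_q+r^{-1}\|f-f_Q\|_{L^q(3Q)}\lesssim|Q|^{1/q}\sup_{\lambda\ge1}\Big(\fint_{\lambda Q}|\D f|^q+|\nabla f|^q\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
Let $Q=Q_1$ and call the supremum $m$. Let $S$ be a multiplier whose symbol is in $C_c^\infty$ and equals $1$ near $0$. The kernel $J$ of $(1-S)\D^{-1}$ is integrable and agrees with a Schwartz function away from $0$. Hence $f_1=J*(1_{Q_4}\D f)$ satisfies $\|f_1\|_q+\|\D f_1\|_q\lesssim m$.

The remainder is $f_2=Sf+J*(1_{\R^n\setminus Q_4}\D f)$. We have $\nabla Sf=S\nabla f$ and $\partial_tSf=\D_nS\,\D f$, and the kernel of $\D_nS$ and its derivatives are $O((1+\|z\|)^{-d-1})$. So each derivative of $f_2$ of positive order is $O(m)$ on $Q_3$, and $|f_Q-f_2(0)|\lesssim m$. Both estimates follow.
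\end{proof}

The right-hand side in Lemma \ref{L:loc} is at most $C\|\D f\|_q$. For $f\in C_c^\infty(Q)$ and $1<q\le p<\infty$ the lemma gives, since $f=0$ on $3Q\setminus Q$,
\begin{equation}\label{E:poinc}
\|f\|_q\lesssim r\|\D f\|_q,\qquad|Q|^{-1/q}\|\D f\|_q\lesssim|Q|^{-1/p}\|\D f\|_p.
\end{equation}

We use a particular mollifier. Let $Y_1,Y_2,\dots$ be independent random points, with $Y_i$ uniform in $Q_{2^{-i}}$. For $m\ge0$ let $\varphi_m$ be the density of $\sum_{i>m}Y_i$. It is even, non-negative and supported in $\overline{Q_{2^{-m}}}$. It is smooth because its Fourier transform decays rapidly, and $\varphi_m(x,t)=2^{md}\varphi_0(2^mx,4^mt)$.

For $f\in C_c^\infty(Q_1)$ put $g_0=\varphi_0*f$, $\psi_0=\varphi_0$, and
\begin{equation}\label{E:LP}
g_j=2^j(\varphi_j-\varphi_{j-1})*f,\quad\psi_j=\varphi_j+\varphi_{j-1}\quad(j\ge1),\qquad f_j=2^{-j}\psi_j*g_j.
\end{equation}
Each $g_j$ is supported in $Q_2$, and $\sum_{j\le m}f_j=\varphi_m*\varphi_m*f$ tends to $f$ with all derivatives. For $j\ge1$, $g_j$ is the convolution of $\D f$ with a dilate of a multiple of $\D^{-1}(\varphi_1-\varphi_0)$. As $\varphi_1-\varphi_0$ is even with mean zero, this kernel has mean zero, and it and its derivatives are $O((1+\|z\|)^{-d-1})$. The Littlewood--Paley and Fefferman--Stein inequalities and \eqref{E:poinc} therefore give
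\begin{equation}\label{E:FS}
\Big\|\Big(\sum_{j\ge0}(Mg_j)^2\Big)^{1/2}\Big\|_q\lesssim\|\D f\|_q.
\end{equation}

\subsection{The boundary value problems}\label{S:bvp}
Let $\omega^P$ and $\omega^{*P}$ be the parabolic measures of $L$ and $L^*$. The solution with datum $f\in C_c(\partial\Omega)$ is $u_f(P)=\int f\,d\omega^P$. The property $(D)_q$ means that $\|\sup_{\Gamma(\cdot)}|u_f|\|_{L^q(\sigma)}\lesssim\|f\|_{L^q(\sigma)}$, and $(D^*)_q$ is the same property for $L^*$.

\begin{definition}\label{D:R}
The problem $(R)_p$ is solvable if
\[
\|\Nt(\nabla u_f)\|_{L^p(\partial\Omega,\sigma)}\le C\|\D f\|_{L^p(\R^n)}
\]
for every admissible cube $Q$ and every $f\in C_c^\infty(Q)$.
\end{definition}

By a partition of unity and \eqref{E:poinc}, this does not depend on $\kappa$. So we may always assume that the fixed dilates of a cube that occur in an argument, and their subcubes, are admissible.

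\begin{remark}\label{R:def}
On a graph domain this is the usual definition, by density. On a cylinder, \cite{DD17} define a global norm by a partition of unity, but their proof uses the hypothesis in the form above, for data that are smooth in one chart. Definition \ref{D:R} always implies their global estimate (Step 7 below). The converse is clear when the norms of overlapping charts are comparable, as on $\mathcal O\times\R$. Without (LM) they need not be comparable \cite{Din26}, which is why we work chart by chart.
\end{remark}

\begin{definition}
A graph domain satisfies (LM) if $D_t^{1/2}\phi\in\BMO(\R^n)$. A cylinder satisfies (LM) if on each admissible cube $\phi$ agrees with a function $\tilde\phi$ on $\R^n$ such that $\|\tilde\phi\|_{\Lip(1,1/2)}+\|D_t^{1/2}\tilde\phi\|_{\BMO}\le C$.

Let $U_i^Q$ be the solution with datum $(x_i-x_i(Q))\eta_Q$, where $x_i(Q)$ is the $i$th coordinate of the centre of $Q$. Condition (T) holds if $\int_Q\Nt(\nabla U_i^Q)\,dz\le C|Q|$ for all admissible $Q$ and $1\le i\le n-1$.
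\end{definition}

\section{Basic Results and Boundary Estimates}

The first three lemmas are classical. See \cite{Aro68,FGS86,Nys97,HL01}, and the accounts in \cite{DD17,BFHH25,Din26} for non-symmetric matrices. Throughout, $\alpha\in(0,1)$ is a structural exponent and boundary values are taken continuously.

\begin{lemma}[Local estimates]\label{L:basic}
If $Lu=0$ in $\frac32B$, where $B$ has radius $r$, then
\begin{equation}\label{E:int}
r^{-1}\osc_Bu+\Big(\fint_B|\nabla u|^2\Big)^{1/2}\lesssim\fint_{\frac32B}|\nabla u|.
\end{equation}
If $Lu=0$ in $T_{2r}(z)$ with smooth boundary values $f$ on $Q_{2r}(z)$, then
\begin{equation}\label{E:cacc}
[u]_{z,r}\lesssim r^{-1}\sup_{T_{2r}(z)}|u|+\sup_{Q_{2r}(z)}(|\nabla f|+r|f_t|).
\end{equation}
If moreover $f=0$, then $|u|\lesssim(h/r)^\alpha\fint_{T_{2r}(z)}|u|$ in $T_r(z)$.
\end{lemma}

Here \eqref{E:cacc} is Caccioppoli's inequality for $u-f$. By \eqref{E:int} and Fubini's theorem, solutions satisfy
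\begin{equation}\label{E:CN}
\Nt^{cr}(\nabla u)\lesssim\CC^ru,\qquad\fint_{T_r(z)}|\nabla u|\lesssim\fint_{Q_{2r}(z)}\Nt(\nabla u).
\end{equation}
On almost every vertical line we also have
\begin{equation}\label{E:vert}
\int_0^r|u-f|\,dh\le r\int_0^r|\nabla u|\,dh.
\end{equation}

\begin{lemma}[Parabolic measure and Green function]\label{L:green}
{\rm(a)} If $\rho=s+\dist(P,y)$ and the times of $P$ and $y$ differ by $\tau$, then
\[
\omega^P(Q_s(y))\lesssim(s/\rho)^{n+\alpha}e^{-c|\tau|/r_0^2}.
\]
{\rm(b)} Given an admissible $Q$, take a backward corkscrew point of a large fixed dilate of $Q$. Let $G$ be the Green function of $L$ and $\mu$ the parabolic measure of $L^*$ with this pole, and put $k(z,r)=\mu(Q_r(z))/|Q_r|$. Then $\mu$ is doubling on $4Q$, and for $Q_r(z)\subset4Q$
\[
\sup_{T_r(z)}G\sim G(V_r(z))\sim G(V_r^\pm(z))\sim r\,k(z,r).
\]
For test functions $\Phi$ vanishing near the pole, $\int\Phi\,d\mu=\int_\Omega(G\Phi_t-A\nabla G\cdot\nabla\Phi)$.

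{\rm(c)} $(D^*)_{p'}$ holds if and only if $d\mu=k\,dz$ with $(\fint_{Q'}k^p)^{1/p}\lesssim\fint_{Q'}k$ for all $Q'\subset4Q$, uniformly in $Q$.
\end{lemma}

Part (a) combines the comparison of $\omega$ with the Green function, Aronson's bound and boundary H\"older continuity. The exponential factor comes from iterating Aronson's bound when the time slices are bounded. By Gehring's lemma, the inequality in (c) improves to some exponent $p_1>p$.

\begin{lemma}[Comparison principle]\label{L:comp}
There is $C_1$ such that non-negative solutions $v_1,v_2$ in $T_{C_1r}(z)$ vanishing on $Q_{C_1r}(z)$ satisfy
\[
v_1(P)\,v_2(V_r^-(z))\lesssim v_2(P)\,v_1(V_r^+(z)),\qquad P\in T_{r/C_1}(z).
\]
\end{lemma}

The next lemma is the H\"older continuity of quotients (compare \cite{FSY99}) in the form we need.

\begin{lemma}\label{L:quot}
Let $G,\mu$ be attached to $Q$ and let $Q_r(z)\subset2Q$. Let $Lw=0$ in $T_r(z)$ and $w=0$ on $Q_r(z)$. There is $b\in\R$ with $|b|\lesssim[w]_{z,r}/k(z,r)$ such that, for $0<s\le r$,
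\[
[w-bG]_{z,s}\lesssim\Big(\frac sr\Big)^\alpha\frac{k(z,s)}{k(z,r)}[w]_{z,r}.
\]
Moreover $[G]_{z,s}\lesssim k(z,s)$, and hence $[w]_{z,s}\lesssim\frac{k(z,s)}{k(z,r)}[w]_{z,r}$.
\end{lemma}

\begin{proof}
The bound for $G$ is \eqref{E:cacc}. Let $v$ be the solution in $T_{r/2}(z)$ equal to $|w|$ on the parabolic boundary. Then $|w|\le v\lesssim r[w]_{z,r}$, and Lemma \ref{L:comp} gives $|w|/G\lesssim[w]_{z,r}/k(z,r)$ in $T_{cr}(z)$.

For $C_1s\le cr$ let $m_-$ and $m_+$ be the infimum and supremum of $w/G$ on $T_{C_1s}(z)$. One of $w-m_-G$ and $m_+G-w$ is at least $\frac12(m_+-m_-)G$ at $V_s^-(z)$. Apply Lemma \ref{L:comp} with this function as $v_2$ and $v_1=G$. It shows that the oscillation of $w/G$ on $T_{s/C_1}(z)$ is at most $(1-c)(m_+-m_-)$. So $w/G$ has a limit $b$ at $z$, and after decreasing $\alpha$,
\[
|w-bG|\lesssim(s/r)^\alpha G\,[w]_{z,r}/k(z,r)\quad\text{in }T_{2s}(z),\qquad 2s\le cr.
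\]
Now use \eqref{E:cacc}. For $s\sim r$ the claim follows from the bound on $b$.
\end{proof}

\subsection*{The normalised setting}
All our hypotheses are invariant under translations and the scaling $u\mapsto r^{-1}u(rX,r^2t)$. So we can take a given cube to be $Q_1$. We then attach $G$ and $\mu$ to $Q_{40}$, multiply both by a constant so that $\mu(Q_1)=1$, and put $s_m=2^{3-m}$.

Call $z\in Q_1$ \emph{$K$-regular} if $K^{-1}\le k(z,r)\le K$ for all $r\le8$. By the weak type bounds for the maximal operators of $dz$ and of $\mu$, the upper bound fails on a set of Lebesgue measure $O(1/K)$ and the lower bound on a set of $\mu$-measure $O(1/K)$. Under $(D^*)_{p'}$ we have $k\in A_\infty$, so
\begin{equation}\label{E:reg}
|\{z\in Q_1:z\text{ is not $K$-regular}\}|\to0\quad\text{as }K\to\infty,
\end{equation}
uniformly in the original cube.

\begin{corollary}\label{C:tel}
Let $z$ be $K$-regular. For $m\ge0$ let $w_m$ be a solution in $T_{s_m}(z)$ vanishing on $Q_{s_m}(z)$, and let $w_{-1}=0$. There are numbers $b_m$, with $b_{-1}=0$, such that
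\[
\sum_{m\ge0}\big(|b_m-b_{m-1}|^2+[w_m-b_mG]_{z,s_m}^2\big)\le C_K\sum_{m\ge0}[w_m-w_{m-1}]_{z,s_m}^2.
\]
\end{corollary}

\begin{proof}
Put $t_i=[w_i-w_{i-1}]_{z,s_i}$. Lemma \ref{L:quot} gives $\beta_i$ with $|\beta_i|\le C_Kt_i$ and $[w_i-w_{i-1}-\beta_iG]_{z,s_m}\le C_K2^{-\alpha(m-i)}t_i$ for $m\ge i$. Take $b_m=\sum_{i\le m}\beta_i$ and apply Young's inequality.
\end{proof}

\begin{lemma}\label{L:pieces}
Let $f\in C_c^\infty(Q_1)$ and $1<q<\infty$. Put $u=u_f$ and $u_j=u_{f_j}$, with $f_j$ as in \eqref{E:LP}. Then
\begin{equation}\label{E:crude}
[u]_{0,8}\lesssim\|\D f\|_q,\qquad|u(X,t)|\lesssim\|\D f\|_q\dist((X,t),Q_2)^{-n-\alpha}e^{-c|t|/r_0^2}.
\end{equation}
If $z$ is $K$-regular and $2^{-j}\le r\le8$, then
\begin{equation}\label{E:high}
[u_j]_{z,r}\le C_K(2^jr)^{-\alpha}Mg_j(z).
\end{equation}
\end{lemma}

\begin{proof}
We have $u_j=\int_{Q_2}g_j(y)v_y\,dy$, where $v_y$ has datum $2^{-j}\psi_j(\cdot-y)$. This datum is $O(2^{jn})$ and is supported within distance $2^{1-j}$ of $y$. By Lemma \ref{L:green}(a),
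\[
|v_y(P)|\lesssim2^{-\alpha j}(2^{-j}+\dist(P,y))^{-n-\alpha},
\]
with the additional exponential factor on a cylinder. Apply Caccioppoli's inequality on dyadic annuli about $y$. For $2^{-j}\le r\lesssim1$, summing over dyadic $\rho$ between $2^{-j}$ and $Cr$,
\begin{equation}\label{E:vy}
[v_y]_{y,r}\lesssim r^{-n-2}\sum_{\rho}\rho^{n+2}\,2^{-\alpha j}\rho^{-n-1-\alpha}\lesssim2^{-\alpha j}r^{-d-\alpha}.
\end{equation}
Since $\|g_j\|_1\lesssim\|\D f\|_q$, summation in $j$ gives \eqref{E:crude}.

Now let $\rho=\|y-z\|$. If $\rho\le8r$, then $[v_y]_{z,r}\lesssim[v_y]_{y,9r}$. If $\rho>8r$, then $v_y$ vanishes on $Q_{\rho/2}(z)$, and Lemma \ref{L:quot} gives $[v_y]_{z,r}\le C_K[v_y]_{z,\rho/2}\le C_K[v_y]_{y,2\rho}$. In both cases \eqref{E:vy} yields $[v_y]_{z,r}\le C_K2^{-\alpha j}(r+\rho)^{-d-\alpha}$. Integrating against $|g_j(y)|$ proves \eqref{E:high}.
\end{proof}

\subsection*{The flux}
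For $\rho>0$ let $\phi^\rho$ be a mollification of $\phi$ with $|\phi^\rho-\phi|\le\rho/2$, $|\nabla\phi^\rho|\lesssim1$ and $|\partial_t\phi^\rho|\lesssim1/\rho$. Fix a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Extend a test function $\theta(z)$ by
\[
\Phi=\theta(z)\,\chi\big((x_0-\phi^\rho(z))/\rho\big).
\]
Then $\Phi=\theta$ for $h<\rho/2$ and $\Phi=0$ for $h>5\rho/2$. If $u$ is a solution with smooth boundary values $f$, define the distribution $\Lambda u$ by
\begin{align}
\langle\Lambda u,\theta\rangle&=\int_\Omega\big((u-f)\Phi_t-f_t\Phi-A\nabla u\cdot\nabla\Phi\big)\label{E:fl1}\\
&=\int_\Omega\big(u\Phi_t-A\nabla u\cdot\nabla\Phi\big)+\int_{\R^n}\phi\,\partial_t(f\theta)\,dz.\label{E:fl2}
\end{align}
The two lines agree because $\int_\Omega\partial_t(f\Phi)=-\int\phi\,\partial_t(f\theta)$. This identity is clear for smooth $\phi$ and passes to uniform limits. Two extensions of $\theta$ differ by an element of $C_c^\infty(\Omega)$, so $\Lambda u$ does not depend on $\rho$. Note that $\Lambda1=0$ and $\Lambda G=\mu$.

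Suppose $\theta$ is supported in $Q_r(z)$ and $|\theta|+r|\nabla\theta|+r^2|\theta_t|\lesssim r^{-d}$. Take $\rho=r/3$ in \eqref{E:fl2}, and note that $\phi$ may be replaced there by $\phi-\phi(z)$. This gives
\begin{equation}\label{E:flux}
\Big|\langle\Lambda u,\theta\rangle-\int\phi\,\partial_t(f\theta)\Big|\lesssim[u]_{z,r},\qquad\Big|\int\phi\,\partial_t(f\theta)\Big|\lesssim\sup_{Q_r(z)}\Big(\frac{|f|}r+r|f_t|\Big).
\end{equation}

For a distribution $\nu$ write $\nu_m(y)=\langle\nu,\varphi_m(\cdot-y)\rangle$. The following lemma turns square summability of the increments of $b_m$ into boundedness.

\begin{lemma}\label{L:mart}
In the normalised setting, assume $d\mu=k\,dz$. Let $\nu$ be a real and $\nn$ an $\R^n$-valued distribution on $Q_6$, and let $E$ be a measurable set of $K$-regular points. Suppose that for each $z\in E$ there are $a_m\in\R^n$, $b_m\in\R$ and $\varepsilon_m\ge0$ such that
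\[
|b_0|+\sup_m|a_m|+\sum_{m\ge0}\big(|a_{m+1}-a_m|^2+|b_{m+1}-b_m|^2+\varepsilon_m^2\big)\le K,
\]
and such that, whenever $m\ge0$ and $\|y-z\|\le3\cdot2^{-m}$,
\[
|\nn_m(y)|\le K,\qquad|\nu_m(y)-a_m\cdot\nn_m(y)-b_m\mu_m(y)|\le\varepsilon_m.
\]
Then for each $\lambda>0$ we have $\sup_m|b_m|\le\lambda$ on $E$ outside a set of measure $C_K/\lambda$.
\end{lemma}

\begin{proof}
We recall a stopping argument of Burkholder and Gundy \cite{BG70}. Let $X_m$ be a martingale with $|X_{m+1}-X_m|\le D_m$, where $D_m$ is known at time $m$. Put $X^*=\sup|X_m-X_0|$, $S(X)^2=\sum|X_{m+1}-X_m|^2$ and $D^*=\sup D_m$. Then
\begin{equation}\label{E:BG}
\PP(X^*>\lambda,\,S(X)+D^*\le N)+\PP(S(X)>\lambda,\,X^*+D^*\le N)\le5N^2/\lambda^2.
\end{equation}
For the first term, stop at the first $m$ at which $D_m$ plus the square function up to time $m$ exceeds $N$. The stopped martingale has square function at most $N$, and Doob's inequality applies. The second term is treated in the same way, using orthogonality of the increments.

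Let $Z_0$ be uniform in $Q_2$ and independent of the $Y_i$ of Section \ref{S:sob}. Put $Z_m=Z_0+Y_1+\dots+Y_m$ and $Z=\lim Z_m$. The density of $Z$ is supported in $\overline{Q_3}$ and is at most $|Q_2|^{-1}$, with equality on $Q_1$. Since $\varphi_m$ is the convolution of $\varphi_{m+1}$ with the law of $Y_{m+1}$, the sequences $\nu_m(Z_m)$, $\nn_m(Z_m)$ and $\mu_m(Z_m)$ are martingales. Also $\mu_m(Z_m)>0$ is the conditional expectation of $k(Z)$ at time $m$. Hence
\[
X_m=\nu_m(Z_m)/\mu_m(Z_m)
\]
is a martingale for the measure $d\PP'=k(Z)\,d\PP$, whose mass is comparable to $1$. For each of these martingales let $D_m$ be the supremum of the absolute increment over all possible values of $Y_{m+1}$.

We have $\|Z_m-Z\|\le2^{-m}$, and every value of $Z_{m+1}$ that is possible at time $m$ lies within $3\cdot2^{-m-1}$ of $Z$. So on the event $\{Z\in E\}$ the hypotheses, with $z=Z$, apply at all these points. By doubling, the corresponding values of $\mu_m$ and $\mu_{m+1}$ lie between $C_K^{-1}$ and $C_K$. Let $\Sigma$ be the sum of the square functions of $\mu_m(Z_m)$ and $\nn_m(Z_m)$. We may assume $\lambda$ is large in terms of $K$. By \eqref{E:BG},
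\[
\PP(Z\in E,\ \Sigma>\lambda^{1/2})\le C_K/\lambda.
\]
On $\{Z\in E\}$ we have
\[
X_m=b_m+a_m\cdot\nn_m(Z_m)/\mu_m(Z_m)+O_K(\varepsilon_m),
\]
and likewise for each possible value of $X_{m+1}$. Therefore $|X_0|+D^*\le C_K$ and $S(X)\le C_K(1+\Sigma)$ there. Applying \eqref{E:BG} for $\PP'$,
\[
\PP'(Z\in E,\ \Sigma\le\lambda^{1/2},\ X^*>\lambda/4)\le C_K/\lambda.
\]
Since $k\ge1/K$ a.e.\ on $E$, the same holds for $\PP$. Finally, on $\{Z\in E\}$ the numbers $X_m$, $b_m$ and $\nu_m(Z)/\mu_m(Z)$ differ by at most $C_K$. So the set of $z\in E$ with $\sup_m|\nu_m(z)/\mu_m(z)|>\lambda/2$ has measure at most $C_K/\lambda$, and $\sup|b_m|\le\lambda$ outside it.
\end{proof}

\section{Proof of Theorem \ref{T:main}}

Steps 1 and 2 prove that the three conditions are necessary, and Steps 3 to 7 that they are sufficient.

\step{1}{$(R)_p$ implies (T) and $(D^*)_{p'}$.}

By scaling, $\|\D((x_i-x_i(Q))\eta_Q)\|_p=C|Q|^{1/p}$. So (T) follows from H\"older's inequality.

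That $(D^*)_{p'}$ holds is the theorem of \cite{DD17}. We recall the argument, to cover graph domains. Given $Q=Q_r(z_0)$, let $f=r\eta_{Q'}$, where $Q'$ is $Q$ moved back in time by $(C_1+4)^2r^2$. Then $u=u_f\ge0$ vanishes on $C_1Q$, and $u(V_r^-(z_0))\gtrsim r$ by boundary H\"older continuity and Harnack's inequality. Lemma \ref{L:comp} gives $G\lesssim k(z_0,r)u$ in $T_{r/C_1}(z_0)$. Average this over $T_s(z)$ and use \eqref{E:vert} and \eqref{E:CN}. We get
\[
\sup_{s\le cr}k(z,s)\lesssim k(z_0,r)\,M(1_Q\Nt(\nabla u))(z),\qquad z\in Q_{cr}(z_0).
\]
As $\|\Nt(\nabla u)\|_p\lesssim|Q|^{1/p}$, this and doubling give the condition of Lemma \ref{L:green}(c).

\step{2}{$(R)_p$ implies (LM).}

Let $Q=Q_r(z_0)$ be admissible, $f\in C_c^\infty(Q)$, $u=u_f$ and $\theta=\eta_Q$. We compute the flux at two heights. First use \eqref{E:fl1} with small $\rho$. By \eqref{E:vert} and \eqref{E:CN},
\[
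|\langle\Lambda u,\theta\rangle|\lesssim\frac1\rho\int_{\{z\in3Q,\ 0<h<3\rho\}}|\nabla u|+\rho\|f_t\|_1\lesssim\int_{6Q}\Nt(\nabla u)+\rho\|f_t\|_1,
\]
and we let $\rho\to0$. Next, since $f\theta=f$, \eqref{E:flux} gives
\[
\Big|\langle\Lambda u,\theta\rangle-\int\phi f_t\Big|\lesssim|Q|\,[u]_{z_0,3r}\lesssim\int_{6Q}\Nt(\nabla u)+r^{-1}\|f\|_1.
\]
By $(R)_p$ and \eqref{E:poinc} we obtain an inequality in which $A$ no longer appears:
\begin{equation}\label{E:key}
\Big|\int\phi f_t\,dz\Big|\lesssim|Q|^{1/p'}\|\D f\|_p,\qquad f\in C_c^\infty(Q).
\end{equation}

Suppose first that \eqref{E:key} holds for all cubes of $\R^n$, as it does on a graph domain. Let $a\in C_c^\infty(Q_1)$ have mean zero and $\|a\|_p\le1$, and let $F=\D^{-1}a$. Write $F=\sum_{l\ge0}F_l$, with $F_0=\eta F$ and $F_l=(\eta_{Q_{2^l}}-\eta_{Q_{2^{l-1}}})F$. For $\|z\|\ge2$ we have $|\partial_x^\beta\partial_t^iF|\lesssim\|z\|^{-d-|\beta|-2i}$. Hence $\|\D F_l\|_p\lesssim2^{-l}2^{-ld/p'}$ for $l\ge1$, and then also $\|\D F_0\|_p\lesssim1$ because $\D F=a$. Applying \eqref{E:key} to each $F_l$,
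\[
|\langle\D_n\phi,a\rangle|=\Big|\int\phi F_t\Big|\lesssim\sum_{l\ge0}2^{-l}.
\]
The interchange of sum and integral is justified by $|\phi(z)-\phi(0)|\lesssim\|z\|$ and $\sum_l|\partial_tF_l|\lesssim\|z\|^{-d-2}$ at infinity. By duality and scaling, $\D_n\phi$ has bounded $L^{p'}$ mean oscillation. Now \eqref{E:HL} gives $D_t^{1/2}\phi\in\BMO$.

On a cylinder, fix an admissible $Q=Q_r(z_0)$ and assume $\phi(z_0)=0$. Put $\tilde\phi=\eta_Q\phi$, which is $\Lip(1,1/2)$ with a uniform constant. For any cube $Q'\subset\R^n$, any $f\in C_c^\infty(Q')$ and any constant $c$,
\[
\int\tilde\phi f_t=\int\phi\,\partial_t\big(\eta_Q(f-c)\big)-\int\phi\,(f-c)\,\partial_t\eta_Q,\qquad|\phi\,\partial_t\eta_Q|\lesssim r^{-1}1_{3Q}.
\]
If $Q'$ is smaller than $Q$, take $c=0$ and use \eqref{E:key} and \eqref{E:poinc}. Otherwise take $c=f_Q$ and use \eqref{E:key} and Lemma \ref{L:loc}. Thus $\tilde\phi$ satisfies \eqref{E:key} for all cubes, and the previous paragraph applies to it.

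\step{3}{An estimate in measure: the exceptional set.}

From now on assume $(D^*)_{p'}$, (LM) and (T), and fix $1<q<p$. In the normalised setting put $U_i=U_i^{Q_{20}}$ and $U=(U_1,\dots,U_{n-1})$. By (T), \eqref{E:CN} and the weak type bound for $M$,
\begin{equation}\label{E:T0}
|\{z\in Q_1:\CC^8U(z)>K\}|\to0\quad\text{as }K\to\infty,
\end{equation}
uniformly in the original cube. This is the only way in which (T) is used.

We claim that there is a function $\epsilon(\lambda)$, tending to $0$ as $\lambda\to\infty$ and independent of the cube, such that
\begin{equation}\label{E:meas}
|\{z\in Q_1:\CC^1u_f(z)>\lambda\}|\le\epsilon(\lambda)\quad\text{if }f\in C_c^\infty(Q_1),\ \|\D f\|_q\le1.
\end{equation}
Fix such an $f$, write $u=u_f$, and decompose $f$ as in \eqref{E:LP}. For $y\in Q_2$ define
\[
\gamma_j(y)=2^{-j}\int\phi(z)\,(\partial_t\psi_j)(z-y)\,dz.
\]
Then $|\gamma_j|\lesssim1$, since $\phi$ may be replaced by $\phi-\phi(y)$. Only the values of $\phi$ on $Q_3$ enter, so by (LM) and \eqref{E:HL} we may assume here that $\D_n\phi\in\BMO(\R^n)$. Up to sign, $\gamma_j=(2^{-j}\D\psi_j)*\D_n\phi$. The kernels $2^{-j}\D\psi_j$ have the same cancellation and decay as those used for \eqref{E:FS}. Subtract from $\D_n\phi$ its mean on $Q_4$ and split it into the parts inside and outside $Q_4$. The Littlewood--Paley and John--Nirenberg inequalities apply to the first part, and the second contributes $O(2^{-j})$. Thus $\|(\sum\gamma_j^2)^{1/2}\|_{L^{q'}(Q_2)}\lesssim1$. With \eqref{E:FS} this shows that
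\[
\pi_j=\varphi_j*(g_j\gamma_j)\qquad\text{satisfy}\qquad\sum_{j\ge0}\|\pi_j\|_1\lesssim1.
\]
Put $\pi=\sum\pi_j$. Let $E$ be the set of $K$-regular points $z$ at which
\[
\CC^8U(z)+M(\nabla f)(z)+\sum_jMg_j(z)^2+\sum_j|\pi_j(z)|\le K.
\]
By \eqref{E:reg}, \eqref{E:T0} and \eqref{E:FS}, $|Q_1\setminus E|\to0$ as $K\to\infty$, uniformly in $f$ and in the cube.

\step{4}{Expansion of $u$ at a point of $E$.}

Fix $z=(x,t)\in E$. In this step and the next, constants may depend on $K$. Put
\[
\tau_m=\sum_{j\ge0}2^{-\alpha|j-m|}Mg_j(z),\qquad\text{so that}\quad\sum_m\tau_m^2\lesssim1.
\]
Regard $x$ as a constant vector. By \eqref{E:vert} we have $[U-x]_{z,r}\lesssim1$ for $r\le8$. Consider the solutions
\[
W_m=\sum_{j\le m}\big(u_j-f_j(z)-\nabla f_j(z)\cdot(U-x)\big),\qquad W_{-1}=0.
\]
On $Q_{3s_j}(z)$ we have $|\partial_x^\beta\partial_t^if_j|\lesssim2^{j(|\beta|+2i-1)}Mg_j(z)$. With \eqref{E:high} this gives $[W_m-W_{m-1}]_{z,s_m}\lesssim Mg_m(z)$. By Taylor's formula, the boundary values $F_m$ of $W_m$ satisfy
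\begin{equation}\label{E:Fm}
s_m^{-1}|F_m|+|\nabla F_m|+s_m|\partial_tF_m|\lesssim\sum_{j\le m}2^{j-m}Mg_j(z)\le\tau_m\quad\text{on }Q_{3s_m}(z).
\end{equation}
Let $H_m$ be the solution with datum $F_m\eta_{Q_{s_m}(z)}$. The maximum principle and \eqref{E:cacc} give $[H_m]_{z,s_m}\lesssim\tau_m$. So $w_m=W_m-H_m$ vanishes on $Q_{s_m}(z)$, and $[w_m-w_{m-1}]_{z,s_m}\lesssim\tau_m$. Corollary \ref{C:tel} provides numbers $b_m$ such that, with $\varepsilon_m=\tau_m+[W_m-b_mG]_{z,s_m}$,
\[
|b_0|^2+\sum_m\big(|b_{m+1}-b_m|^2+\varepsilon_m^2\big)\lesssim1.
\]
Put $a_m'=\sum_{j\le m}\nabla f_j(z)=\varphi_m*\varphi_m*\nabla f(z)$. Then $|a_m'|\lesssim M(\nabla f)(z)\lesssim1$ and $|a_m'-a_{m-1}'|\lesssim Mg_m(z)$. We have arrived at
\begin{equation}\label{E:exp}
u=\sum_{j\le m}f_j(z)+a_m'\cdot(U-x)+b_mG+(W_m-b_mG)+\sum_{j>m}u_j,
\end{equation}
where $\sum_{j>m}[u_j]_{z,s_m}\lesssim\tau_m$ by \eqref{E:high}. In particular
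\begin{equation}\label{E:Cb}
\CC^1u(z)\lesssim1+\sup_m|b_m|.
\end{equation}

\step{5}{The flux of the expansion.}

Let $\|y-z\|\le3\cdot2^{-m}$ and $\theta=\varphi_m(\cdot-y)$. Then \eqref{E:flux} applies with $r=s_m$. It gives $|(\Lambda U)_m(y)|=|\langle\Lambda(U-x),\theta\rangle|\lesssim1$. Applied to the last two terms of \eqref{E:exp}, together with \eqref{E:Fm}, it gives
\begin{equation}\label{E:Lu}
(\Lambda u)_m(y)=a_m'\cdot(\Lambda U)_m(y)+b_m\mu_m(y)+\sum_{j>m}\int\phi\,\partial_t(f_j\theta)+O(\varepsilon_m).
\end{equation}
The remaining sum comes from the motion of the boundary, and we compare it with $\pi$. For $j>m$ and $y'\in Q_2$,
\begin{multline*}
2^{-j}\int\phi\,\partial_t\big(\psi_j(\cdot-y')\theta\big)-\gamma_j(y')\theta(y')\\
=2^{-j}\int(\phi-\phi(y'))\,\partial_t\big(\psi_j(\cdot-y')(\theta-\theta(y'))\big).
\end{multline*}
The right side is $O(2^{m-j}2^{md})$ and vanishes unless $y'\in Q_{s_m}(z)$. The same is true of $(\theta-\varphi_j*\theta)(y')$. Integrating against $g_j(y')$ and using $|\gamma_j|\lesssim1$, we find
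\[
\int\phi\,\partial_t(f_j\theta)=\int\pi_j\theta+O(2^{m-j}Mg_j(z)),\qquad j>m.
\]
For $j\le m$ we have $|\nabla\pi_j|+2^{-j}|\partial_t\pi_j|\lesssim2^jMg_j(z)$ on $Q_{s_m}(z)$, so
\[
\int\pi_j\theta=\pi_j(z)+O(2^{j-m}Mg_j(z)),\qquad j\le m.
\]
Hence \eqref{E:Lu} becomes
\[
(\Lambda u-\pi)_m(y)=-\sum_{j\le m}\pi_j(z)+a_m'\cdot(\Lambda U)_m(y)+b_m\mu_m(y)+O(\varepsilon_m).
\]
The hypotheses of Lemma \ref{L:mart} therefore hold, with a constant depending on $K$, for
\[
\nu=\Lambda u-\pi,\qquad\nn=(1,\Lambda U),\qquad a_m=\Big(-\sum_{j\le m}\pi_j(z),\,a_m'\Big).
\]
By that lemma and \eqref{E:Cb}, the measure in \eqref{E:meas} is at most $|Q_1\setminus E|+C_K/\lambda$. Choosing first $K$ and then $\lambda$ large proves \eqref{E:meas}.

\step{6}{The $L^p$ estimate near the support of the datum.}

Let $f\in C_c^\infty(Q_1)$ and $u=u_f$. Put $H=M(|\D f|^q+|\nabla f|^q)^{1/q}$ and $O_\lambda=\{z\in Q_1:\CC^1u(z)>\lambda\}$, which is open. By \eqref{E:meas}, $|O_\lambda|<|Q_1|$ for $\lambda\ge\lambda_*=C\|\D f\|_q$. Fix such a $\lambda$. Let $Q$, of radius $r$, be a maximal parabolic dyadic subcube of $Q_1$ contained in $O_\lambda$. Its parent contains a point $z'\notin O_\lambda$. It follows that
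\begin{equation}\label{E:large}
\fint_{T_s(z)}|\nabla u|\lesssim\lambda,\qquad z\in Q,\quad r\le s\le1.
\end{equation}
Indeed, if $s+4r\le1$ we use $T_s(z)\subset T_{s+4r}(z')$, and otherwise we use \eqref{E:crude}.

Suppose $H\le\gamma\lambda$ at some point of $Q$, where $0<\gamma<1$. Write $u=f_Q+v+w$, where $v$ has datum $\eta_Q(f-f_Q)$. By Lemma \ref{L:loc}, $\|\D(\eta_Q(f-f_Q))\|_q\lesssim\gamma\lambda|Q|^{1/q}$. So \eqref{E:meas}, rescaled to $3Q$, gives
\[
|\{z\in Q:\CC^rv>\lambda\}|\lesssim\epsilon(c/\gamma)|Q|.
\]
The solution $w$ vanishes on $2Q$. For $z\in Q$ we have $[w]_{z,r}\lesssim\lambda$, by \eqref{E:vert}, \eqref{E:large} and the rescaled bound \eqref{E:crude} for $v$. Lemma \ref{L:quot} then gives
\begin{equation}\label{E:locw}
\CC^rw\lesssim\lambda\,M(k1_{2Q})\Big/\fint_{2Q}k\qquad\text{on }Q,
\end{equation}
a version of the local estimates of \cite{She07,Din26}. By the reverse H\"older inequality with exponent $p_1>p$, we get $|\{z\in Q:\CC^rw>N\lambda/2\}|\lesssim N^{-p_1}|Q|$. For large $N$, \eqref{E:large} shows that $\CC^ru>N\lambda$ on $O_{N\lambda}\cap Q$. Summing over $Q$,
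\[
|O_{N\lambda}\cap\{H\le\gamma\lambda\}|\le C\big(N^{-p_1}+\epsilon(c/\gamma)\big)|O_\lambda|.
\]
Choose $N$ and then $\gamma$ so that the factor on the right is at most $\frac12N^{-p}$. Multiply by $\lambda^{p-1}$, integrate from $\lambda_*$ to a finite upper limit, absorb, and let the limit tend to infinity. Since $q<p$, the maximal theorem and \eqref{E:poinc} give
\begin{equation}\label{E:near}
\int_{Q_1}(\CC^1u)^p\lesssim\lambda_*^p+\|H\|_p^p\lesssim\|\D f\|_p^p.
\end{equation}

\step{7}{The estimate away from the support.}

Let $f\in C_c^\infty(Q_1)$ and $\|\D f\|_p=1$. Apply \eqref{E:near}, rescaled to $Q_4$, and \eqref{E:CN}. This bounds $\Nt^c(\nabla u)$ in $L^p(Q_4)$. The rest of the cones over $Q_4$ contributes $O(1)$, by \eqref{E:crude} and Caccioppoli's inequality.

Cover $\partial\Omega\setminus Q_4$, with bounded overlap, by admissible cubes $Q'$ of radius $r'\sim c\min(\rho,r_0)$, where $\rho=\dist(Q',Q_2)\gtrsim1$. The solution vanishes on $4Q'$. Lemma \ref{L:quot} and the reverse H\"older inequality, used as in \eqref{E:locw}, control the cones up to height $cr'$. Caccioppoli's inequality controls the rest. With \eqref{E:crude} we get
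\[
\Big(\fint_{Q'}\Nt(\nabla u)^p\Big)^{1/p}\lesssim(r')^{-1}\rho^{-n-\alpha}e^{-c|t'|/r_0^2},
\]
where $t'$ is the time of the centre of $Q'$. Each dyadic range of $\rho\le r_0$ contributes $O(\rho^{d-p(d+\alpha)})$ to $\int\Nt(\nabla u)^p$. The remaining cubes are summable by the exponential factor. This proves $(R)_p$.

On a cylinder the same bounds show that the $L^p$ norm of $\Nt(\nabla u_f)$ over a time slab of length $r_0^2$, at time distance $lr_0^2$ from the support of $f$, is $O(e^{-cl}\|\D f\|_p)$. So the pieces of a partition of unity can be summed by Young's inequality. Mollifying each piece in its chart and using Fatou's lemma gives the global estimate mentioned in Remark \ref{R:def}. \qed

\section{Proof of Theorem \ref{T:ex}}

Both examples use the following observation. Suppose that near each admissible cube $L$ has a solution $g\sim\delta$, with uniform constants. Lemma \ref{L:comp}, applied to $G$ and $g$ in both orders, gives $G/g\sim k(z,r)$ on $T_{cr}(z)$. Hence
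\begin{equation}\label{E:flat}
k(z,s)\sim k(z,r),\qquad0<s\le r.
\end{equation}
So $(D^*)_q$ holds for all $1<q<\infty$. Moreover, by Lemma \ref{L:quot}, a solution $w$ vanishing on $Q_r(z)$ satisfies $\CC^rw(z)\lesssim[w]_{z,r}$.

\medskip\noindent\emph{Proof of (a).}
Consider first the half-space. Let $\zeta$ be smooth, with $\zeta(s)=s$ for $s\le1$ and $\zeta(s)=0$ for $s\ge2$. For small $\epsilon'>0$ put
\[
W=\epsilon'\sum_{j\ge1}j^{-1/2}4^{-j}\cos(2^jx_1)\,\zeta(2^jx_0),\qquad a=\frac{1-\partial_0^2W}{1+\partial_1^2W},
\]
and let $A=\operatorname{diag}(1,a,1,\dots,1)$. The sum is locally finite in $\{x_0>0\}$, and
\[
|\partial_0^2W|+|\partial_1^2W|\lesssim\epsilon'\sum_{2^jx_0\le2}j^{-1/2}2^jx_0\lesssim\epsilon'\big(\log(2+1/x_0)\big)^{-1/2}.
\]
So $A$ is smooth inside, extends continuously by $I$ to the boundary, and satisfies $|A-I|\le\epsilon$ if $\epsilon'$ is small. The function $x_0$ solves both $Lu=0$ and $L^*u=0$. By the observation, $(D)_q$ and $(D^*)_q$ hold for all $q$.

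The function $v=x_1+\partial_1W$ is continuous up to the boundary and equals $x_1$ there. It is a solution, because
\[
\partial_0^2v+\partial_1(a\,\partial_1v)=\partial_0^2\partial_1W+\partial_1(1-\partial_0^2W)=0.
\]
At height $x_0=2^{-m}$,
\[
\frac{v-x_1}{x_0}=-\epsilon'\sum_{j\le m}j^{-1/2}\sin(2^jx_1).
\]
This lacunary series has coefficients that are not square summable, so its partial sums are unbounded for a.e.\ $x_1$ \cite[Chapter V, \S6]{Zyg59}. If $\Nt^c(\nabla v)(z)$ were finite, then summing \eqref{E:int} along the vertical line over $z$ would give $v-x_1=O(x_0)$ on that line. Thus $\Nt^c(\nabla v)=\infty$ a.e., for every $c>0$.

Let $Q=Q_r$ and $u=U_1^Q$. Then $u-v$ vanishes on $2Q$, so $\CC^{r/2}(u-v)$ is bounded on $Q$. By \eqref{E:CN}, $\Nt(\nabla u)=\infty$ a.e.\ on $Q$.

For bounded $\mathcal O$, replace $a$ by $1+\beta(a-1)$, where $\beta(X)$ is a cutoff equal to $1$ near the origin and supported where $\mathcal O$ agrees with the half-space. Near the flat part of the boundary $x_0$ is still a solution. Near the rest $A=I$, and the Green function of the Laplacian is a solution comparable to $\delta$. The argument now applies with $r$ small. \qed

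\medskip\noindent\emph{Proof of (b).}
Let $P_s\phi$ be the convolution of $\phi$ with the parabolic dilate of $\varphi_0$ at scale $s$. We use the Dahlberg--Kenig--Ne\v{c}as--Stein map $\Psi(\rho,z)=\rho+P_{\gamma\rho}\phi(z)$, as in \cite{HL96}. Since $\phi$ is $\Lip(1,1/2)$, for small $\gamma>0$
\[
|\Psi_\rho-1|+\rho|\Psi_{\rho\rho}|\le\tfrac1{10},\qquad|\nabla_x\Psi|+\rho|\nabla_x\Psi_\rho|+\rho|\Psi_t|\lesssim1.
\]
Define $\rho\in C^\infty(\Omega)$ by $x_0=\Psi(\rho,z)$, and put $g=\partial_0(\rho^2/2)=\rho/\Psi_\rho$. Then $g\sim\delta$, $\partial_0g\sim1$ and $|\nabla g|+|\rho\rho_t|\lesssim1$. Define $A$ on the standard basis by
\[
A\e_i=\e_i\quad(i\ge1),\qquad A\e_0=\frac1{\partial_0g}\Big((N+\rho\rho_t)\e_0-\sum_{i\ge1}(\partial_ig)\e_i\Big).
\]
For a large constant $N$ this matrix is bounded and uniformly elliptic. We have $A\nabla g=(N+\rho\rho_t)\e_0$, so $\di(A\nabla g)=\partial_0\partial_t(\rho^2/2)=g_t$. Hence \eqref{E:flat} holds, and so does $(D^*)_q$ for all $q$.

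Also $Lx_i=0$ for $i\ge1$. So for a cube $Q$ of radius $r$, the function $w=U_i^Q-(x_i-x_i(Q))$ is a solution vanishing on $2Q$. For $z\in Q$ we get $\CC^{r/2}w(z)\lesssim[w]_{z,r/2}\lesssim1$. Since $|U_i^Q|\lesssim r$, Caccioppoli's inequality and \eqref{E:CN} give $\Nt(\nabla U_i^Q)\lesssim1$ on $Q$. This is (T). The last assertion follows from Theorem \ref{T:main}. \qed

\section{Proof of Theorem \ref{T:DKP}}

\noindent\emph{Proof of (a).}
Necessity is part of Theorem \ref{T:main}. For sufficiency it is enough to derive \eqref{E:T0} from $(D^*)_{p'}$ and \eqref{E:wDKP}. Work in the normalised setting, fix $i$, and let $w=U_i-x_i$, where $x_i$ is the coordinate function. Then $w$ vanishes on $Q_{40}$.

Let $E$ be the set of $K$-regular $z$ for which $\sum_m\alpha_m^2\le K$, where $\alpha_m=\alpha_A(z,s_m)$. Since $\sum\alpha_m^2\lesssim\int_0^{16}\alpha_A(z,s)^2\,ds/s$, \eqref{E:wDKP} and \eqref{E:reg} show that $|Q_1\setminus E|\to0$ uniformly as $K\to\infty$.

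Fix $z\in E$ and let $A_m$ be the mean of $A$ on $T_{s_m}(z)$. Then $|A_{m+1}-A_m|\lesssim\alpha_m$ and $Lw=-\di((A-A_m)\e_i)$. Let $\xi_m$ solve
\[
L\xi_m=-\di\big(1_{T_{s_m}(z)}(A-A_m)\e_i\big)\quad\text{in }\Omega
\]
with zero lateral and initial data. It is obtained by exhausting $\Omega$ with smooth domains, and it is continuous up to the boundary because the vector field is bounded. The energy inequality and \eqref{E:vert} give $[\xi_m]_{z,s_m}\lesssim\alpha_m$. Apply Corollary \ref{C:tel} to $w_m=w-\xi_m$. We obtain $b_m$ such that, with $\varepsilon_m=\alpha_m+[w-b_mG]_{z,s_m}$,
\[
|b_0|^2+\sum_m\big(|b_{m+1}-b_m|^2+\varepsilon_m^2\big)\le C_K.
\]
In particular $\CC^8U_i(z)\le C_K(1+\sup|b_m|)$.

Let $\|y-z\|\le3\cdot2^{-m}$, and let $\Phi$ extend $\theta=\varphi_m(\cdot-y)$ with $\rho=s_m/3$. By \eqref{E:fl1},
\begin{align*}
(\Lambda U_i)_m(y)&=\int_\Omega(w\Phi_t-A\nabla w\cdot\nabla\Phi)-\int_\Omega A\e_i\cdot\nabla\Phi\\
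&=b_m\mu_m(y)-A_m\e_i\cdot\int_\Omega\nabla\Phi+O(\varepsilon_m).
\end{align*}
The divergence theorem on time slices gives $-\int_\Omega\nabla\Phi=\nn_m(y)$, where $\nn=(1,-\nabla\phi)$ is bounded. So Lemma \ref{L:mart} applies with $\nu=\Lambda U_i$ and $a_m=A_m\e_i$. It yields
\[
|\{z\in Q_1:\CC^8U_i>\lambda\}|\le|Q_1\setminus E|+C_K/\lambda,
\]
which proves \eqref{E:T0}. \qed

\medskip\noindent\emph{Proof of (b).}
Hardy's inequality on vertical lines, and Poincar\'e's inequality on a box at height $\sim s$ above $Q_s(z)$, give
\[
\alpha_A(z,s)^2\lesssim s^{-n-2}\int_{T_{Cs}(z)}\big(\delta^2|\nabla A|^2+\delta^4|\partial_tA|^2\big).
\]
By Fubini's theorem the Carleson hypothesis implies \eqref{E:wDKP}. Under this hypothesis, on a graph domain with $D_t^{1/2}\phi\in\BMO$, the problem $(D^*)_q$ is solvable for some $q<\infty$; see \cite{RN03,DPP17} and the account in the introduction of \cite{BFHH25}. Part (a) then gives $(R)_{q'}$. The converse is Theorem \ref{T:main}. \qed

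\medskip\noindent\emph{Proof of (c).}
By \cite{BHMN25}, if the Dirichlet problem for the heat equation is solvable in some $L^q$, $q<\infty$, above a $\Lip(1,1/2)$ graph, then $D_t^{1/2}\phi\in\BMO$. This condition is invariant under time reversal. So $(D^*)_{p'}$ implies (LM), and (a) applies. \qed

\end{document}
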